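\documentclass[11pt,letterpaper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}

\title{Auerbach bases in $C[0,1]$ and in all separable $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $K$ be a compact metric space. We construct a Schauder basis $(x_j)$ of the real or complex space $C(K)$ whose coefficient functionals $(f_j)$ satisfy
\[
\|x_j\|=\|f_j\|=1\quad\text{for every }j.
\]
This settles the question whether $C[0,1]$ has an Auerbach basis. We also prove that every separable $C^*$-algebra has an Auerbach basis.
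\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a separable Banach space. A finite or infinite sequence $(x_j,f_j)$ in $X\times X^*$ is an \emph{Auerbach system} if
\[
f_i(x_j)=\delta_{ij},\qquad \|x_j\|=\|f_j\|=1.
\]
Since $f_j(x_j)=1$, it suffices to check that both norms are at most one. The system is an \emph{Auerbach basis} if the $x_j$ span a dense subspace and the $f_j$ separate the points of $X$. It is a \emph{normal basis} if, in addition, $(x_j)$ is a Schauder basis.

Auerbach proved that every finite-dimensional space has such a basis. In 1932, Banach~\cite{Banach} asked what remains true in separable spaces. Day~\cite{Day} found an infinite Auerbach system in every infinite-dimensional space. Davis and Johnson~\cite{DJ} obtained biorthogonal systems with dense span and $\|x_j\|\|f_j\|\le1+\varepsilon$. Ovsepian and Pe\l czy\'nski~\cite{OP} obtained bounded systems that have dense span and also separate points, and Pe\l czy\'nski~\cite{Pel} lowered their bound to $1+\varepsilon$. These arguments do not reach $\varepsilon=0$.

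The unit vectors form a normal basis of $c_0$ and $\ell_p$, and the Haar system is a normal basis of $L_p[0,1]$ for $1\le p<\infty$. The classical space left over is $C[0,1]$. The Faber--Schauder basis has coefficient functionals of norm $2$, and the cosine system has functionals of norm $4/\pi$. Whether $C[0,1]$ has an Auerbach basis, or even a normal basis, is an old question; see \cite{GMZ,HMVZ} for the problem of Auerbach bases and \cite{Singer} for normal bases. The closest result we know is due to Bogucki~\cite{Bogucki}, who constructed Auerbach bases of $C(K)$ for countable compact $K$. His basis consists of functions with finitely many values, and on a connected space such functions are constant.

Our method comes from the work of He, Wang, Zhang and Zhu~\cite{HWZZ} on uniformly bounded bases of spherical harmonics. They construct a large system of good functions and complete it by a few bad ones. They then absorb each bad function into a group of good ones, by assigning it to the constant column of a Haar matrix \cite[Lemma~7.2]{HWZZ}. This device goes back to Olevskii~\cite{Olevskii} and is also used in \cite{OP,GFR}. In these works it is combined with the triangle inequality, and so it loses a constant.

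We show that absorption can be free of loss when the functionals are measures. If a real measure $\mu$ satisfies $|\mu|\le|\lambda|$, then $\lambda+\mu$ keeps the sign of $\lambda$, so a function that norms $\lambda$ also norms $\lambda+\mu$. We therefore choose the good functionals to dominate the unwanted part of the bad one, and mix by a Hadamard matrix. This gives the following two theorems.

\begin{theorem}\label{thm:CK}
For every nonempty compact metric space $K$, the real or complex space $C(K)$ has a normal basis. The basis consists of real functions, begins with the constant $1$, and has basis constant at most $16$.
\end{theorem}

\begin{theorem}\label{thm:Cstar}
Every separable complex $C^*$-algebra has an Auerbach basis.
\end{theorem}

One cannot ask for a Schauder basis in Theorem~\ref{thm:Cstar}, because Szankowski's theorem~\cite{Sz} yields separable $C^*$-algebras without the approximation property. We make no claim about general separable Banach spaces.

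Section~2 recalls Haar systems on zero-dimensional spaces. Section~3 contains the absorption lemma in $\ell_\infty^N$, and Section~4 transfers it to $C(K)$. In Section~5 we construct Cantor sets of states on a $C^*$-algebra. These are used in Section~6 to enlarge finite Auerbach systems. Both theorems are proved in Section~7.

\section{Trees and Haar systems}

Let $Z$ be a nonempty zero-dimensional compact metrizable space. A \emph{tree} on $Z$ is a family of nonempty clopen sets $Z_\sigma$, indexed by binary words, that separates the points of $Z$ and is formed as follows. We start with $Z_\varnothing=Z$. A set $Z_\sigma$ with at least two points is the disjoint union of $Z_{\sigma0}$ and $Z_{\sigma1}$. A singleton is not split.

Every such $Z$ has a tree: embed $Z$ in $\{0,1\}^{\mathbb N}$ and split each set according to the first coordinate that is not constant on it. If $Z$ is a Cantor set, then every word occurs.

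\begin{lemma}\label{lem:haar}
Given a tree on $Z$, there is a probability measure $\nu$ with $\nu(Z_\sigma)=2^{-|\sigma|}$. The functions $1$ and $h_\sigma=\one_{Z_{\sigma0}}-\one_{Z_{\sigma1}}$, listed by nondecreasing length of $\sigma$, form a normal basis of $C(Z)$ with basis constant one. The coefficient functionals are $\nu$ and $2^{|\sigma|}h_\sigma\nu$.
\end{lemma}

\begin{proof}
The sets of level $n$, together with the singletons of smaller level, form a partition of $Z$. By compactness, the mesh of these partitions tends to zero. The prescribed masses are consistent, so they define $\nu$. The listed functions are orthogonal in $L^2(\nu)$, and
$\int|h_\sigma|\,d\nu=\int h_\sigma^2\,d\nu=2^{-|\sigma|}$.
Hence we have an Auerbach system. Each partial sum operator is the conditional expectation onto a finite clopen partition. These operators are contractions and converge strongly to the identity.
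\end{proof}

\section{The finite-dimensional absorption}

We identify the dual of $\ell_\infty(\Omega)$ with $\ell_1(\Omega)$ when $\Omega$ is finite. All vectors and functionals constructed in Sections~3 and~4 are real, and the estimates hold over both scalar fields. In the first lemma, the index $*$ stands for the vector to be absorbed.

\begin{lemma}\label{lem:absorb}
Let $T$ be a finite set with $\#T\ge7$. Let $(w_\tau)_{\tau\in T}$ be real numbers with $|w_\tau|\le1$ and $\sum_\tau|w_\tau|\le2$. Then $\ell_\infty(\{*\}\sqcup T)$ has a normal basis $(v_j,\lambda_j)$ with basis constant at most $3$ such that
\begin{equation}\label{eq:cone}
|\lambda_j(\tau)|\ge|w_\tau|\,|\lambda_j(*)|\quad\text{for all $j$ and all }\tau\in T.
\end{equation}
\end{lemma}

\begin{proof}
We first find powers of two $m_\tau$ such that
\begin{equation}\label{eq:weights}
\frac{|w_\tau|}8\le m_\tau\le\frac18,\qquad \sum_{\tau\in T}m_\tau=\frac78.
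\end{equation}
Round each nonzero $|w_\tau|/8$ up to a power of two. These weights have sum at most $1/2$. Give very small weights to the other indices, so that the total is at most $7/8$. Suppose that the total is less than $7/8$, and let $s$ be a smallest weight. Then $s<1/8$, since $\#T\ge7$, and the deficit is a positive integer multiple of $s$. Thus we may double this weight. After finitely many doublings we obtain \eqref{eq:weights}.

Put $m_*=1/8$. List the indices by nonincreasing weight, and assign to them consecutive subintervals of $[0,1)$ whose lengths are the weights. All these intervals are dyadic. They define a tree on $\{*\}\sqcup T$ whose measure is $m$. Since no weight exceeds $1/8$, the tree has eight sets $S_0,\dots,S_7$ of level three. One of them is $\{*\}$.

The first eight Haar functions span the functions that are constant on each $S_k$. Let $(H_{jk})_{j,k=0}^7$ be a Hadamard matrix, and replace the first eight pairs of the Haar basis by
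\[
v_j=\sum_{k=0}^7H_{jk}\one_{S_k},\qquad \lambda_j=v_jm,\qquad 0\le j\le7.
\]
The result is again a normal basis. For these eight functionals, \eqref{eq:cone} follows from \eqref{eq:weights}. All the other functionals vanish at $*$.

A partial sum operator $Q$ with fewer than eight terms is an orthogonal projection in $L^2(m)$, and $Qv$ is constant on each $S_k$. Hence
$\|Qv\|_\infty\le\sqrt8\,\|Qv\|_{L^2(m)}\le3\|v\|_\infty$.
The remaining partial sum operators are those of the Haar basis.
\end{proof}

\begin{lemma}\label{lem:block}
Let $I\ne\varnothing$ and $L$ be finite sets, and let $(w_{pa})_{p\in L,a\in I}$ be a real matrix with $\sum_a|w_{pa}|\le2$ for each $p$. Let $k\ge\#L+3$ and $\Omega=(I\times\{0,1\}^k)\sqcup L$. Write $\nu_a(v)$ for the mean of $v$ over $\{a\}\times\{0,1\}^k$, and define $R$ on $\ell_\infty(\Omega)$ by
\[
(Rv)(a,\sigma)=\nu_a(v),\qquad (Rv)(p)=\sum_{a\in I}w_{pa}\nu_a(v).
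\]
Then there is an Auerbach system $(v_j,\lambda_j)$ in $\ell_\infty(\Omega)$ such that, for all $v$ and $r$,
\begin{equation}\label{eq:block}
\sum_j\lambda_j(v)v_j=v-Rv,\qquad
\Bigl\|\sum_{j\le r}\lambda_j(v)v_j\Bigr\|\le12\|v\|.
\end{equation}
In particular, $Rv_j=0$ and $\lambda_j\circ R=0$.
\end{lemma}

\begin{proof}
Put $T_l=I\times\{0,1\}^l$. For $\tau\in T_l$ with $l\le k$, let $\one_\tau$ be the indicator of the set of extensions of $\tau$ in $T_k$, and let $\nu_\tau$ be the mean over this set. For $l<k$ and $p\in L$, set
\[
u_\tau=\one_{\tau0}-\one_{\tau1},\qquad
d_\tau=\tfrac12(\nu_{\tau0}-\nu_{\tau1}),\qquad
c_p=\delta_p-\sum_aw_{pa}\nu_a.
\]
The pairs $(u_\tau,d_\tau)$ and $(\one_p,c_p)$ are biorthogonal and satisfy the identity in \eqref{eq:block}. All their norms equal one, except that $1\le\|c_p\|\le3$.

Assign distinct levels $l\in\{3,\dots,k-1\}$ to the points of $L$. Suppose that $p$ has level $l$. For $\tau=(a,\sigma)\in T_l$, put $w_\tau=2^{-l}w_{pa}$. Then $c_p=\delta_p-\sum_{\tau\in T_l}w_\tau\nu_\tau$, and Lemma~\ref{lem:absorb} applies with $T=T_l$. For each pair $(v,\lambda)$ of the basis given there, set
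\[
v'=v(*)\one_p+\sum_{\tau\in T_l}v(\tau)u_\tau,\qquad
\lambda'=\lambda(*)c_p+\sum_{\tau\in T_l}\lambda(\tau)d_\tau.
\]
Replace $(\one_p,c_p)$ and the pairs of level $l$ by the pairs $(v',\lambda')$. This change of basis preserves biorthogonality and the identity in \eqref{eq:block}. The summands of $v'$ have disjoint supports, so $\|v'\|=1$. With $\alpha=\lambda(*)$ and $\beta_\tau=\lambda(\tau)$, we have
\[
\lambda'=\alpha\delta_p+\sum_{\tau\in T_l}
\Bigl(\frac{\beta_\tau-\alpha w_\tau}2\,\nu_{\tau0}
-\frac{\beta_\tau+\alpha w_\tau}2\,\nu_{\tau1}\Bigr).
\]
Therefore, by \eqref{eq:cone},
\[
\|\lambda'\|=|\alpha|+\sum_\tau\max\{|\beta_\tau|,|\alpha w_\tau|\}
=|\alpha|+\sum_\tau|\beta_\tau|=1.
\]

List the pairs level by level. For a sum over complete levels, each coordinate is $0$, $c_p(v)$ or $\nu_\tau(v)-\nu_a(v)$. Such a sum has norm at most $3\|v\|$. Within one level, the coefficients $c_p(v)$ and $d_\tau(v)$ have modulus at most $3\|v\|$. By Lemma~\ref{lem:absorb}, an initial part of a level contributes at most $9\|v\|$. This proves \eqref{eq:block}. The last assertion follows from biorthogonality.
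\end{proof}

\section{Construction of projections on $C(K)$}

Throughout this section, $K$ is a compact metric space, $K_0\subset K$ is a nonempty perfect set, and every point of $K\setminus K_0$ is isolated. Let $\mathcal A$ be the set of real continuous functions on $K$ whose restriction to $K_0$ is locally constant on a dense relatively open subset of $K_0$. A continuous function of finitely many members of $\mathcal A$ belongs to $\mathcal A$.

\begin{lemma}\label{lem:partition}
Every finite open cover of $K$ has a subordinate partition of unity in $\mathcal A$.
\end{lemma}

\begin{proof}
By the usual construction, it suffices to find Urysohn functions in $\mathcal A$. Let $g\colon K\to[0,1]$ be continuous, with values $0$ and $1$ on two given disjoint closed sets. Let $D$ be countable and dense in $K_0$. Choose a Cantor set $W\subset(0,1)\setminus g(D)$, and let $G$ be the distribution function of a nonatomic probability measure on $W$. Then $G\circ g$ has the same values on the two closed sets. It is locally constant on the open set $K\setminus g^{-1}(W)$, which contains $D$.
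\end{proof}

A \emph{node} is a Cantor set that is nowhere dense in $K_0$, together with a tree and its measure. Every nonempty relatively open subset of $K_0$ contains a node. We call a projection $P$ on $C(K)$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
Pf=\sum_{a\in I}\nu_a(f)\varphi_a+\sum_{t\in J}f(t)\one_{\{t\}},
\end{equation}
where $(Z_a,\nu_a)_{a\in I}$ is a finite nonempty family of disjoint nodes, $J\subset K\setminus K_0$ is finite, and the functions $\varphi_a\in\mathcal A$ satisfy
\[
\varphi_a|_{Z_b}=\delta_{ab},\qquad \varphi_a|_J=0,\qquad \sum_a|\varphi_a|\le2.
\]
In particular, $\|P\|\le2$. We write $\osc(f,\cdot)$ for the modulus of continuity of $f$. The next proof uses peaked partitions of unity, as in Michael and Pe\l czy\'nski~\cite{MP}.

\begin{proposition}\label{prop:step}
Let $P$ be admissible and $0<\varepsilon\le1$. There are an admissible projection $P'$ and a finite Auerbach system $(x_j,f_j)$ in $C(K)$ such that, for all $f\in C(K)$,
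\begin{enumerate}
\item[(i)] $Px_j=0$, $f_j\circ P=0$ and $P'f=Pf+\sum_jf_j(f)x_j$;
\item[(ii)] $\|\sum_{j\le r}f_j(f)x_j\|\le12\|f\|$ for every $r$;
\item[(iii)] $\|P'f-f\|\le\osc(f,2\varepsilon)+\varepsilon\|f\|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $P$ as in \eqref{eq:admissible}. Choose $0<\delta\le\varepsilon$ such that
\begin{equation}\label{eq:delta}
\sum_a|\varphi_a(s)-\varphi_a(t)|\le\varepsilon\quad\text{whenever }\dist(s,t)<\delta.
\end{equation}
Cover $K_0$ by finitely many nonempty relatively open sets of diameter less than $\delta$. In each of them choose a new node on which every $\varphi_a$ is constant. Since nodes are nowhere dense, the old and new nodes can be taken pairwise disjoint. The points at distance at least $\delta$ from all the new nodes form a compact set of isolated points, hence a finite set.

Let $(Z_p)_{p\in L}$ consist of the new nodes and of the singletons from this finite set that are not in $J$. Let $\nu_p$ be the measure of the node or the point mass, respectively. Let $w_{pa}$ be the value of $\varphi_a$ on $Z_p$.

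Choose $k\ge\#L+3$ so large that the sets $Z_{a,\sigma}$ of level $k$ in the old nodes have diameter less than $\delta$. Each of them is a node, with measure $\nu_{a,\sigma}=2^k\nu_a|_{Z_{a,\sigma}}$. We now have disjoint sets $Z_\omega$ and probability measures $\nu_\omega$ indexed by the set $\Omega$ of Lemma~\ref{lem:block}.

If $Z_\omega$ is a singleton, put $O_\omega=Z_\omega$. Otherwise put
\[
O_\omega=\{t:\dist(t,Z_\omega)<\delta\}\setminus\Bigl(J\cup\bigcup_{\omega'\ne\omega}Z_{\omega'}\Bigr).
\]
These sets and $J$ form an open cover of $K$. By Lemma~\ref{lem:partition}, there are nonnegative $\theta_\omega\in\mathcal A$, vanishing outside $O_\omega$, with $\sum_\omega\theta_\omega=\one_{K\setminus J}$. Necessarily $\theta_\omega=1$ on $Z_\omega$. Define
\[
Tv=\sum_{\omega\in\Omega}v(\omega)\theta_\omega,\qquad
Uf=(\nu_\omega(f))_{\omega\in\Omega}.
\]
Both maps are contractions, $UT$ is the identity, and $UP=RU$.

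Take $(v_j,\lambda_j)$ from Lemma~\ref{lem:block}, and put $x_j=Tv_j$ and $f_j=\lambda_j\circ U$. This is an Auerbach system satisfying (ii). We have $f_j\circ P=\lambda_j\circ RU=0$. Moreover, $x_j$ vanishes on $J$, and $Rv_j=0$ gives $\nu_a(x_j)=0$ for all $a$. Hence $Px_j=0$. Thus (i) holds with $P'=P+TU-TUP$.

Put $r_a=\varphi_a-TU\varphi_a\in\mathcal A$. Then
\begin{equation}\label{eq:Pprime}
P'f=\sum_{t\in J}f(t)\one_{\{t\}}+\sum_{\omega\in\Omega}\nu_\omega(f)\theta_\omega+\sum_{a\in I}\nu_a(f)r_a.
\end{equation}
Each $r_a$ vanishes on $J$ and on every $Z_\omega$, and \eqref{eq:delta} gives $\sum_a|r_a|\le\varepsilon$. Also $|\nu_\omega(f)-f(t)|\le\osc(f,2\delta)$ whenever $\theta_\omega(t)\ne0$. This proves (iii).

Finally, \eqref{eq:Pprime} has the form \eqref{eq:admissible}. The function attached to $Z_{a,\sigma}$ is $\theta_{a,\sigma}+2^{-k}r_a$, and the function attached to a new node $Z_p$ is $\theta_p$. Their moduli have sum at most $1+\varepsilon\le2$. For a singleton $Z_p$ we have $\theta_p=\one_{Z_p}$, and we add this point to $J$.
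\end{proof}

\section{Cantor sets of states}

Throughout this section, $B$ is a nonzero separable $C^*$-algebra without minimal projections. That is, there is no projection $p\ne0$ with $pBp=\mathbb Cp$. We fix a faithful representation of $B$ on a separable Hilbert space. Elements $x,y$ of a $C^*$-algebra are \emph{orthogonal} if $x^*y=xy^*=0$. A sum of pairwise orthogonal contractions is a contraction.

Let $Z$ be a set of states of $B$ that is empty or is a Cantor set in the weak$^*$ topology. We call $Z$ \emph{thin} if there is a commutative $C^*$-subalgebra $C=C_0(Y)$ of $B$ with the following properties.
\begin{enumerate}
\item[(a)] The states in $Z$ restrict to distinct characters of $C$. We thereby regard $Z$ as a compact subset of $Y$.
\item[(b)] The spectral measure of $C$ in the fixed representation vanishes on $Z$.
\end{enumerate}
For $x\in B$, write $\widehat x(\omega)=\omega(x)$. By (a), the cyclic vector of a state $\omega\in Z$ is an eigenvector of $C$. Hence
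\begin{equation}\label{eq:mult}
\omega(cx)=\omega(xc)=\omega(c)\omega(x),\qquad c\in C,\ x\in B.
\end{equation}
By Tietze's theorem, each function in the unit ball of $C(Z)$ equals $\widehat c$ for a contraction $c\in C$.

\begin{lemma}\label{lem:spikes}
Let $Z$ be thin and let $b\in B$ be a contraction. Let $U_1,\dots,U_N$ be disjoint clopen subsets of $Z$, and let $\varphi_j\in C(U_j)$ satisfy $|\varphi_j|\le1$. There are contractions $b_j\in B$ such that
\[
\widehat b_j=\varphi_j\ \text{on }U_j,\qquad
\widehat b_j=\widehat b\ \text{on }Z\setminus U_j,\qquad
\Bigl\|\sum_{j=1}^N(b_j-b)\Bigr\|\le4.
\]
\end{lemma}

\begin{proof}
Choose disjointly supported $h_j\in C$ with $0\le h_j\le1$, equal to $1$ near $U_j$ and to $0$ on $Z\setminus U_j$. Extend $\varphi_j$ to a contraction $s_j\in C$ supported in $\{h_j=1\}$. Put
\[
b_j=(1-h_j)b(1-h_j)+s_j.
\]
The two summands are orthogonal, so $\|b_j\|\le1$. The values of $\widehat b_j$ follow from \eqref{eq:mult}. With $h=\sum_jh_j$, we have
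\[
\sum_j(b_j-b)=-hb-bh+\sum_jh_jbh_j+\sum_js_j,
\]
and each of the four terms is a contraction.
\end{proof}

\begin{lemma}\label{lem:fresh}
Let $Z$ be thin, and let $u\in B$ be self-adjoint of norm one. There is a Cantor set $Z'$ of states, disjoint from $Z$, such that $Z\cup Z'$ is thin and $|\widehat u|\ge1/2$ on $Z'$.
\end{lemma}

\begin{proof}
Put $\eta=1/100$. After changing the sign of $u$ if necessary, choose a unit vector $\xi$ with $\langle u\xi,\xi\rangle>1-\eta$. By (b), there is $h\in C$ with $0\le h\le1$ and $\|h\xi\|<\eta$ that equals $1$ on an open neighborhood $O$ of $Z$. Put
\[
b=(1-h)u(1-h),\qquad c=(b-(1-3\eta))_+,\qquad D=\overline{cBc}.
\]
Since $\langle b\xi,\xi\rangle>1-3\eta$, the hereditary subalgebra $D$ is nonzero. It is orthogonal to $C_0(O)$.

Let $C'=C_0(Y')$ be a maximal commutative $C^*$-subalgebra of $D$. Suppose that $p$ is the indicator of an isolated point of $Y'$. Then $pBp\subset D$ commutes with $C'$, and maximality gives $pBp=\mathbb Cp$. This is excluded, so $Y'$ has no isolated points. It therefore contains uncountably many disjoint Cantor sets. The Hilbert space is separable, so one of them, say $W$, has spectral measure zero.

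The states of $B$ whose restrictions to $C'$ belong to $W$ form a compact metrizable space. Restriction maps this space continuously onto $W$. A continuous map between compact metric spaces with uncountable image is injective on some Cantor set. Indeed, take an uncountable set on which it is injective, and form a dyadic system of shrinking closed balls with disjoint images, centered at condensation points in that set. Let $Z'$ be a Cantor set of states obtained in this way.

By \eqref{eq:mult}, the states in $Z$ vanish on $C'$ and those in $Z'$ vanish on $C_0(O)$. Thus $Z$ and $Z'$ are disjoint, and the algebra $C_0(O)\oplus C'$ shows that $Z\cup Z'$ is thin.

Let $\omega\in Z'$, and work in its GNS representation, with cyclic vector $\zeta$. Some element of $C'\subset D$ fixes $\zeta$. Hence $\zeta$ lies in the closure of the range of $c$, and
\[
\|(1-h)\zeta\|^2\ge\langle b\zeta,\zeta\rangle\ge1-3\eta.
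\]
Since $h^2+(1-h)^2\le1$, we get $\|h\zeta\|^2\le3\eta$. Consequently,
$\omega(u)\ge1-3\eta-2\sqrt{3\eta}>1/2$.
\end{proof}

All thin sets below are obtained from the empty set by repeated use of Lemma~\ref{lem:fresh}. Each Cantor set is given a tree when it is added, and $\nu$ denotes the sum of the corresponding measures. Let $\cM(Z)$ be the space of functionals
\[
\mu(x)=\int_Z\widehat x\,g\,d\nu,\qquad g\text{ locally constant on }Z.
\]
Put $\sigma_\mu=\bar g/|g|$ where $g\ne0$, and $\sigma_\mu=0$ elsewhere. A contraction $x$ with $\widehat x=\sigma_\mu$ shows that $\|\mu\|=\int|g|\,d\nu$. When $Z$ is enlarged, densities are extended by zero.

\begin{lemma}\label{lem:represent}
Let $Z$ be thin, let $E\subset B$ be a finite-dimensional subspace, and let $\lambda\in E^*$. Suppose that $r>0$ and $r\ge6\|\lambda\|$. There is a Cantor set $Z'$, disjoint from $Z$, such that $Z\cup Z'$ is thin and the following hold.
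\begin{enumerate}
\item[(i)] $\|x\|\le5\max_{Z'}|\widehat x|$ for all $x\in E$.
\item[(ii)] Some $\rho\in\cM(Z')$ satisfies $\rho|_E=\lambda$ and $\|\rho\|=r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $E\ne\{0\}$. Take a finite $1/20$-net of the unit sphere of $E$. For each of its elements, the real or the imaginary part has norm at least $1/2$. Apply Lemma~\ref{lem:fresh} successively to these parts, after normalization, and let $Z'$ be the union of the added sets. Since $1/4-1/20=1/5$, we obtain (i).

The restrictions to $E$ of the functionals in the unit ball of $\cM(Z')$ form an absolutely convex set. By (i) and the bipolar theorem, its closure contains the ball of radius $1/5$ in $E^*$. As $E^*$ is finite-dimensional, the set itself contains the ball of radius $1/6$. Hence $\lambda$ has an extension in $\cM(Z')$ of norm at most $r$. To make the norm equal to $r$, add a suitable multiple of a nonzero element of $\cM(Z')$ that vanishes on $E$.
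\end{proof}

\section{Extension of finite Auerbach systems}

Let $A$ be a separable $C^*$-algebra. We use two standard facts about AF algebras \cite[Chapter~III]{Davidson}. A separable $C^*$-algebra is AF if each finite subset can be approximated from a finite-dimensional subalgebra. An extension of an AF algebra by an AF algebra is AF.

By the first fact and Zorn's lemma, $A$ has a maximal AF ideal $\cI$, possibly zero. By the second, $B=A/\cI$ has no nonzero AF ideal. A minimal projection generates an ideal isomorphic to the compact operators on a Hilbert space, so $B$ has no minimal projections.

\begin{lemma}\label{lem:AF}
The ideal $\cI$ has an Auerbach basis $(e_l,g_l)_{l\ge1}$, possibly finite or empty, and projections $p_1\le p_2\le\cdots$ such that
\[
e_l=p_le_lp_l,\qquad g_l(x)=g_l(p_lxp_l),\quad x\in\cI.
\]
\end{lemma}

\begin{proof}
By \cite[Section~III.1]{Renault}, $\cI$ is the reduced $C^*$-algebra of a second countable, locally compact Hausdorff \'etale groupoid $G$ with totally disconnected unit space. By \cite[Proposition~II.4.2]{Renault}, the identity on $C_c(G)$ extends to an injective contraction $\iota\colon\cI\to C_0(G)$.

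Partition $G$ into countably many compact open bisections $V_i$. If $f\in C(V_i)$, then $f^*f$ is supported on the unit space, so the $C^*$-norm of $f$ is its supremum norm. Take the union of Haar bases of the spaces $C(V_i)$, and compose their functionals with $x\mapsto\iota(x)|_{V_i}$. This is an Auerbach system. Its closed span contains $C_c(G)$, and its functionals separate points because $\iota$ is injective. For $p_l$, take the indicator of the union of the sources and ranges of the bisections that carry $e_1,\dots,e_l$.
\end{proof}

For the rest of this section, assume that $B\ne\{0\}$, and let $q\colon A\to B$ be the quotient map. We regard states and functionals on $B$ as functionals on $A$. Extend $g_l$ to $A$ by $g_l(x)=g_l(p_lxp_l)$, which preserves its norm. With $p_0=0$, put
\[
A_n=(1-p_n)A(1-p_n).
\]
This $C^*$-algebra is orthogonal to $e_1,\dots,e_n$, is annihilated by $g_1,\dots,g_n$, and is mapped onto $B$ by $q$. In particular, every contraction in $B$ lifts to a contraction in $A_n$.

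A \emph{stage} consists of a thin set $Z$, an integer $n\ge0$ and a finite Auerbach system $(x_i,f_i)$ in $A$ whose spans $E=\spn\{x_i\}$ and $F=\spn\{f_i\}$ satisfy
\begin{equation}\label{eq:stage}
e_1,\dots,e_n\in E,\qquad F\subset\spn\{g_1,\dots,g_n\}+\cM(Z).
\end{equation}
A stage is \emph{extended} by enlarging $Z$, increasing $n$ or adding pairs. The old pairs are never changed. We write $E'$ and $F'$ for the spans in an extension.

Fix a stage and put $F_0=F\cap\cM(Z)$. By \eqref{eq:stage}, $F_0$ consists of the elements of $F$ that vanish on $e_1,\dots,e_n$. Restriction identifies $F$ with $E^*$. Hence there are $\mu_1,\dots,\mu_n\in\cM(Z)$ such that
\begin{equation}\label{eq:F}
F=F_0\oplus\spn\{g_l+\mu_l:l\le n\}.
\end{equation}
If $x\in E\cap\cI$, then $x-\sum_{l\le n}g_l(x)e_l$ belongs to $E$ and is annihilated by $F$. Thus
\begin{equation}\label{eq:EI}
E\cap\cI=\spn\{e_1,\dots,e_n\}.
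\end{equation}

We first absorb the next basis vector of $\cI$.

\begin{lemma}\label{lem:ideal}
If $e_{n+1}$ exists, the stage has an extension with $n+1$ in place of $n$.
\end{lemma}

\begin{proof}
Write $e=e_{n+1}$ and $g=g_{n+1}$. By \eqref{eq:EI}, $g|_E$ induces a functional $\lambda$ on $q(E)$. Choose a power of two $N\ge2$ such that $M=N-1\ge6\|\lambda\|$. Apply Lemma~\ref{lem:represent} $2M$ times. We obtain functionals $\rho_k^\epsilon$, for $1\le k\le M$ and $\epsilon=\pm1$, carried by disjoint new Cantor sets, such that
\[
\|\rho_k^\epsilon\|=1,\qquad \rho_k^\epsilon=g/M\ \text{on }E.
\]

There are pairwise orthogonal contractions $s_k^\epsilon\in A_{n+1}$ with $\widehat{s_k^\epsilon}=\sigma_{\rho_k^\epsilon}$ on the enlarged thin set. To see this, choose a self-adjoint element of the associated commutative algebra that embeds the thin set in $[1,2]$. Lift it to a self-adjoint element of $A_{n+1}$. Then apply disjointly supported continuous functions of modulus at most one that vanish at $0$ and have the required values on the embedded set.

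Let $(H_{jk})_{j,k=0}^M$ be a Hadamard matrix with $H_{j0}=1$ for all $j$. Set
\[
x_j'=e-\sum_{k=1}^MH_{jk}(s_k^{+1}-s_k^{-1}),\qquad
f_j'=\frac1N\Bigl(g-\sum_{k=1}^M\rho_k^{H_{jk}}\Bigr).
\]
The summands of $x_j'$ are orthogonal, so $\|x_j'\|\le1$. Also $\|f_j'\|\le(1+M)/N=1$. Since $g(x_j')=1$ and $\rho_k^\epsilon(x_j')=-\epsilon H_{jk}$,
\[
f_i'(x_j')=\frac1N\sum_{k=0}^MH_{ik}H_{jk}=\delta_{ij}.
\]
Each $f_j'$ vanishes on $E$. Each $x_j'$ is annihilated by $g_1,\dots,g_n$ and by $\cM(Z)$, hence by $F$. Finally, $\sum_jx_j'=Ne$. Adding these pairs therefore gives \eqref{eq:stage} for $n+1$.
\end{proof}

The other two extensions are constructed in $B$ and then lifted.

\begin{lemma}\label{lem:lift}
Let $Z_1\supset Z$ be thin, and let $(b_j,\lambda_j)$ be a finite Auerbach system in $B$ with $\lambda_j\in\cM(Z_1)$. Suppose that, for every $j$,
\[
\lambda_j|_E=0,\qquad f(b_j)=0\ \ (f\in F_0),\qquad \sum_{l\le n}|\mu_l(b_j)|\le1.
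\]
Then the $b_j$ have lifts $x_j'$ such that adding the pairs $(x_j',\lambda_j)$ extends the stage.
\end{lemma}

\begin{proof}
Lift $b_j$ to a contraction $\tilde b_j\in A_n$, and put $x_j'=\tilde b_j-\sum_{l\le n}\mu_l(b_j)e_l$. This is a sum of two orthogonal contractions. By \eqref{eq:F}, it is annihilated by $F$.
\end{proof}

The next lemma is an exact form of the averaging argument of Davis and Johnson~\cite{DJ}.

\begin{lemma}\label{lem:vector}
For $y\in A$ and $\varepsilon>0$, there is an extension with $\dist(q(y),q(E'))<\varepsilon$.
\end{lemma}

\begin{proof}
Put $b=t\,q\bigl(y-\sum_if_i(y)x_i\bigr)$, where $t>0$ is so small that $\|b\|\le1$ and $\sum_l|\mu_l(b)|\le1$. Then $F_0$ annihilates $b$. Add a new Cantor set to $Z$ and divide it into $N$ nonempty clopen sets. On the $j$th of them, choose a locally constant density whose functional $\lambda_j$ has norm one and annihilates $q(E)$ and $b$. This is possible because these are finitely many linear conditions.

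Apply Lemma~\ref{lem:spikes} on the enlarged thin set, with $U_j$ the support of $\lambda_j$ and $\varphi_j=\sigma_{\lambda_j}$. Then $\lambda_j(b_j)=1$, and $\lambda_i(b_j)=\lambda_i(b)=0$ for $i\ne j$. Since $\widehat b_j=\widehat b$ on $Z$, Lemma~\ref{lem:lift} applies. The mean of the $b_j$ is within $4/N$ of $b$. It remains to take $N>4/(t\varepsilon)$.
\end{proof}

\begin{lemma}\label{lem:functional}
For $\mu\in\cM(Z)$ and $\varepsilon>0$, there is an extension with $\dist(\mu,F')<\varepsilon$.
\end{lemma}

\begin{proof}
The functional $\sum_i\mu(x_i)f_i$ agrees with $\mu$ on $E$. It therefore vanishes on $e_1,\dots,e_n$ and belongs to $F_0$. After subtracting it and rescaling, we may assume that $\mu|_E=0$ and $\|\mu\|=1$. In particular, $\mu\notin F_0$. Let $g$ be the density of $\mu$, and put $\sigma=\sigma_\mu$.

Let $V$ be the space of functions on $Z$ that are constant on the sets of level $m$ of the trees. Choose $m$ so that $V$ contains $g$, the densities of the $\mu_l$ and the densities of all elements of $F_0$. Since $\mu\notin F_0$, there is $\psi\in V$ such that
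\[
\int\psi g\,d\nu=1,\qquad
\int\psi g'\,d\nu=0\quad\text{for every density $g'$ from }F_0.
\]
We have no bound for $\psi$, so we spread it over $N=2^k$ functions.

For $r\ge m$, partition $Z$ into clopen sets $U_1,\dots,U_N$ according to the digits $r+1,\dots,r+k$ in the trees. Then $N\int_{U_j}v\,d\nu=\int v\,d\nu$ for $v\in V$. Let $\lambda_j^0$ be the functional with density $Ng\one_{U_j}$, and put
\[
\varphi_j=\sigma\one_{U_j}+\frac{\psi-\sigma}{N-1}\,\one_{Z\setminus U_j}.
\]
The $\lambda_j^0$ have norm one and mean $\mu$. Since $\int\sigma g\,d\nu=\int\psi g\,d\nu=1$, we have
\begin{equation}\label{eq:spread}
N\int_{U_i}\varphi_jg\,d\nu=\delta_{ij},\qquad
\int\varphi_jv\,d\nu=\frac1N\int\psi v\,d\nu\quad(v\in V).
\end{equation}
Fix $N$ so large that $\|\psi-\sigma\|_\infty\le N-1$ and $\|\psi\|_\infty\sum_l\|\mu_l\|\le N$.

Let $0<\delta<\varepsilon$. By uniform continuity, $\lambda_j^0(x)\to\mu(x)=0$ for each $x\in q(E)$ as $r\to\infty$. Fix $r$ so that every $\lambda_j^0$ has norm at most $\delta/6$ on $q(E)$. By Lemma~\ref{lem:represent}, there are functionals $\rho_j$ of norm $\delta$, carried by disjoint new Cantor sets, with $\rho_j=\lambda_j^0$ on $q(E)$. Set
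\[
\lambda_j=\frac{\lambda_j^0-\rho_j}{1+\delta}.
\]
Choose contractions $b_j\in B$ with $\widehat b_j=\varphi_j$ on $Z$ and $\widehat b_j=-\sigma_{\rho_j}$ on the union of the new sets. By \eqref{eq:spread} and the choice of $N$, the pairs $(b_j,\lambda_j)$ satisfy the hypotheses of Lemma~\ref{lem:lift}. The mean of the functionals $(1+\delta)\lambda_j$ is within $\delta$ of $\mu$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:CK} and~\ref{thm:Cstar}}

\begin{proof}[Proof of Theorem~\ref{thm:CK}]
If $K$ is countable, it is zero-dimensional and Lemma~\ref{lem:haar} applies. Otherwise, let $K_0\ne\varnothing$ be the perfect kernel of $K$. We use the fact that a biorthogonal system with dense span and uniformly bounded partial sum operators is a Schauder basis.

\smallskip
\noindent\textit{Case 1: every point of $K\setminus K_0$ is isolated.}
Choose a node with measure $\nu$. Start with the pair $(1,\nu)$ and the admissible projection $P_0f=\nu(f)1$. Given $P_{n-1}$, apply Proposition~\ref{prop:step} with $\varepsilon=1/n$, call the new projection $P_n$, and append the new pairs.

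By (i) and induction, the pairs chosen so far form an Auerbach system whose sum operator is $P_n$. By (iii), $P_nf\to f$ for every $f$. By (ii), every partial sum operator has norm at most $2+12=14$. We have obtained a normal basis. This case includes $K=[0,1]$.

\smallskip
\noindent\textit{Case 2: the general case.}
The open set $K\setminus K_0$ is countable, so it has a base of compact open sets. Write it as a disjoint union of nonempty compact open sets $V_i$, with $\operatorname{diam}V_i\to0$ if there are infinitely many. Choose $t_i\in V_i$, and a tree on $V_i$ with measure $\nu_i$. Case~1 applies to the compact set $K'=K_0\cup\{t_i\}_i$. Let $(x_j,f_j)$ be the resulting basis of $C(K')$.

Define $T\colon C(K')\to C(K)$ and $U\colon C(K)\to C(K')$ by keeping the values on $K_0$ and setting
\[
(Tf)|_{V_i}=f(t_i),\qquad (Uf)(t_i)=\nu_i(f).
\]
The condition on the diameters makes these functions continuous. Both maps are contractions, and $UT$ is the identity. The pairs $(Tx_j,f_j\circ U)$, together with the nonconstant Haar pairs of all the $V_i$, form an Auerbach system. Its span is dense, because
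\[
f-TUf=\sum_i(f-\nu_i(f))\one_{V_i}
\]
converges uniformly. Merge these sequences into one, beginning with $1$ and preserving the order within each. In a partial sum, the first sequence contributes at most $14\|f\|$. The Haar pairs contribute at most $2\|f\|$, by Lemma~\ref{lem:haar} and the disjointness of the $V_i$. Hence the system is a normal basis with basis constant at most $16$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Cstar}]
If $B=\{0\}$, use Lemma~\ref{lem:AF}. Otherwise, let $(y_k)$ be a dense sequence in $A$ in which each term occurs infinitely often. Begin with the empty stage. At step $k$, make the following finitely many extensions.
\begin{enumerate}
\item Apply Lemma~\ref{lem:ideal}, unless the basis of $\cI$ is exhausted.
\item Apply Lemma~\ref{lem:vector} to $y_k$ with $\varepsilon=1/k$.
\item Enlarge $Z$ by Lemma~\ref{lem:represent}(i) so that $\|q(y_k)\|\le5\max_Z|\widehat y_k|$.
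\item For each set $U$ of level at most $k$ in the trees present after (3), apply Lemma~\ref{lem:functional} to the density $\one_U$ with $\varepsilon=1/k$.
\end{enumerate}
The union of all the stages is an Auerbach system. By (1), its closed span contains $\cI$. By (2), its span has dense image in $A/\cI$. Hence its span is dense in $A$.

Suppose that $x\in A$ is annihilated by all its functionals. By (4), $\int_U\widehat x\,d\nu=0$ for every set $U$ in every tree. Thus $\widehat x$ vanishes on all the thin sets. By (3),
\[
\|q(y_k)\|\le5\|y_k-x\|\quad\text{for every }k,
\]
and so $q(x)=0$. Now $x\in\cI$, and \eqref{eq:F} gives $g_l(x)=0$ for every $l$. By Lemma~\ref{lem:AF}, $x=0$.
\end{proof}

\end{document}
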